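\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\jet}{\mathfrak{j}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}

\title{Generic instanton moduli spaces of infinite topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

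\begin{abstract}
Let $\ell\geq 3$ and let $X$ be a closed simply connected $4$-manifold with $b^+(X)$ large in terms of $\ell$. We show that for a generic $C^\ell$ metric, every $SU(2)$ instanton moduli space of large charge has infinite dimensional rational homology. This happens in a range of degrees which does not depend on the charge, so the Atiyah--Jones conjecture fails for generic $C^\ell$ metrics on $X$.
\end{abstract}

Let $(X,g)$ be a closed, oriented, simply connected Riemannian $4$-manifold with $b^+=b^+(X)>0$. A connection $A$ on the $SU(2)$-bundle with $c_2=k>0$ is an instanton of charge $k$ if
\begin{equation}\label{eq:ASD}
F_A^+=0.
\end{equation}
We write $\cB_k^*$ for the space of irreducible connections modulo gauge and $M_k(g)\subset\cB_k^*$ for the moduli space of irreducible instantons.

\begin{definition}
A metric is regular if, for every $k>0$, all instantons are irreducible and have $d_A^+$ surjective. A property holds for a generic $C^\ell$ metric if it holds on a countable intersection of open dense sets of $C^\ell$ metrics.
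\end{definition}

For $\ell\geq3$ a generic $C^\ell$ metric is regular, by the theorem of Freed and Uhlenbeck \cite{FU}, \cite[Section 4.3]{DK}. Then $M_k(g)$ is a smooth orientable manifold of dimension $8k-3(1+b^+)$, in general noncompact. This leaves two basic questions about its topology. The first is whether it has finite type. The second is the generic form of the Atiyah--Jones conjecture: does the inclusion $M_k(g)\subset\cB_k^*$, or its framed version, induce isomorphisms in homology through a range which tends to infinity with $k$? Neither question can be decided by examining a particular metric, since that metric may be exceptional. Our main result answers the first.

\begin{theorem}\label{Main}
For every $\ell\geq3$ there is a number $b(\ell)$ with the following property. If $b^+(X)\geq b(\ell)$, there are $i_0$ and $k_0$, depending only on $\ell$ and $b^+(X)$, such that for a generic $C^\ell$ metric $g$ and every $k\geq k_0$ the map
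$$\bigoplus_{i\leq i_0}H_i(M_k(g);\Q)\longrightarrow\bigoplus_{i\leq i_0}H_i(\cB_k^*;\Q)$$
has an infinite dimensional kernel.
\end{theorem}

Since $i_0$ is independent of the charge, this also answers the second.

\begin{theorem}\label{Main2}
If $b^+(X)\geq b(\ell)$, the Atiyah--Jones conjecture is false for a generic $C^\ell$ metric on $X$. This holds for framed and unframed moduli spaces, in homology and in homotopy.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The theorems apply, for instance, to smooth surfaces of high degree in $\mathbb{CP}^3$ and to connected sums of many copies of $\mathbb{CP}^2$ or $S^2\times S^2$.
\item For these generic metrics and $k\geq k_0$, the manifold $M_k(g)$ is not homotopy equivalent to a finite complex. Hence its Uhlenbeck compactification has no triangulation in which the ideal instantons form a subcomplex.
\item The number $b(\ell)$ grows with $\ell$. We make no claim about generic metrics in the $C^\infty$ topology, or about real analytic metrics.
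\end{enumerate}
\end{remark}

The proof follows the scheme of Oliveira's construction of monopoles \cite{Ol}. One first solves the abelian equation on the whole manifold with point singularities, subject to a cohomological condition. One then fills in each singularity with a concentrated standard solution and corrects the error in adapted weighted spaces. Here Dirac monopoles are replaced by abelian dipoles, and large mass BPS monopoles by small BPST instantons. The new point is to place the dipoles where three harmonic forms vanish to high order. Part of the leading obstruction to gluing then disappears, and is replaced by a quadratic interaction $K$ between the abelian fields.

Section \ref{sec:prelim} contains the computations on $\R^4$ and the linear theory on $X$. In section \ref{sec:dipoles} we show that, for a small collinear cluster, a representation theoretic cancellation makes $K$ so weak that a $C^\ell$-small change of metric can make it positive in all but a bounded number of directions. We use this to produce a cusp of bounded index in a model for the obstruction map. Section \ref{sec:gluing} carries out the gluing. Section \ref{sec:orbits} turns the cusp into a homology class and finishes with Baire's theorem.

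Atiyah and Jones \cite{AJ} made their conjecture for $S^4$; see the introduction of \cite{Ga} for the question on other $4$-manifolds. It was proved for the round sphere by Boyer, Hurtubise, Mann and Milgram \cite{BHMM}, and, with K\"ahler metrics, for ruled surfaces by Hurtubise and Milgram \cite{HM} and for rational surfaces by Gasparim \cite{Ga}. For general metrics, Taubes \cite{Ta89} proved the stable version, in which one passes to the limit over $k$. On the finiteness side, Feehan \cite{Fe} showed that generic moduli spaces have finite $L^2$ volume and diameter when $b^+=0$, or for $SO(3)$-bundles with $w_2\neq0$. These hypotheses exclude obstructed gluing to the trivial connection, which is the situation studied here.

That gluing problem and the leading term of its obstruction map are due to Taubes \cite{Ta84} and Donaldson \cite{Do}, and the estimates in section \ref{sec:gluing} are variants of theirs. The way we vary the metric comes from \cite{FU}. The idea of deducing generic wild behaviour from a dense set of degenerate situations is borrowed from dynamics, in particular from Kaloshin \cite{Ka}, who builds on work of Gonchenko, Shilnikov and Turaev.

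\section{Preliminaries}\label{sec:prelim}

We identify $\mathfrak{su}(2)$ with $(\R^3,\times)$ and sum over repeated indices $a,b,c\in\{1,2,3\}$. Conformal structures near a metric $g$ correspond to small bundle maps $h:\Lambda^+\to\Lambda^-$. We write $g_h$ for the representative with the same volume form as $g$. A $2$-form $\omega$ is self-dual for $g_h$ if $\omega^-=h\omega^+$, and anti-self-dual if $\omega^+=h^*\omega^-$. We often use Aronszajn's theorem \cite{Ar}: a nonzero closed self-dual or anti-self-dual form on a connected manifold cannot vanish on an open set.

\subsection{Dipoles on $(\R^4,g_E)$}

Write $x=(t,y)\in\R\times\R^3$ and $Z=\{y=0\}$. The group $SO(3)$ rotates $y$, and spin $j$ refers to its irreducible representation of dimension $2j+1$. We identify $\Lambda^\pm$ with $\R^3$ by $\theta\mapsto dt\wedge(\theta\cdot dy)\pm*_3(\theta\cdot dy)$. The operators $\nabla$, $\dv$, $\curl$, $\Hess$ act in $y$. For a vector valued function $\phi$ put
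$$\mathcal D\phi=-(\dv\phi)\,dt+(\partial_t\phi-\curl\phi)\cdot dy .$$
Then $d^+\mathcal D\phi=\frac12(\partial_t^2+\nabla^2)\phi$. Where $\phi$ is harmonic, $d\mathcal D\phi$ is the anti-self-dual form
\begin{equation}\label{eq:F}
\partial_t^2\phi-\partial_t\curl\phi+\nabla\dv\phi .
\end{equation}

A \emph{source} is a compactly supported $\R^3$-valued distribution $S$. It pairs with self-dual forms, and $S^\flat$ denotes the self-dual current with $\int S^\flat\wedge\omega=\langle S,\omega\rangle$. Let $G=1/(4\pi^2|x|^2)$ and $\alpha_S^0=\mathcal D(G*S)$, so that $d^+\alpha^0_S=-S^\flat$. Off the support of $S$ we put $F^0_S=d\alpha^0_S$. For the dipole $S=\theta\delta_0$, formula \eqref{eq:F} shows that $F^0_S(x)$ is a nonzero constant times $|x|^{-4}$ times a rotation of $\theta$. The rotation is trivial on $Z$. If $S$ has finite support and $F_S^0$ vanishes around it, then $S$ annihilates all germs of closed self-dual forms, by Stokes' theorem.

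A matrix $\mu$ defines the $\mathfrak{su}(2)$-valued source $\mu\delta_x$ with components $\mu e_b\,\delta_x$. For $m,\lambda>0$ and $R\in SO(3)$, the BPST instanton in 't Hooft's singular gauge is
\begin{equation}\label{eq:BPST}
B^b=\mathcal D\big(\log(1+\lambda^2mG)\,Re_b\big),\qquad\text{that is,}\qquad B=\frac{\lambda^2\alpha^0_{mR\delta_0}}{1+\lambda^2mG}.
\end{equation}
The sources $mR\delta_x$ form an $8$-manifold, with tangent space
$$T(x,R)=T_0(x,R)\oplus\{R\,\partial_v\delta_x : v\in\R^4\},\qquad T_0(x,R)=\{\mu R\,\delta_x:\mu\in\R I\oplus\mathfrak{so}(3)\}.$$

Let $\cJ$ be the graded space of closed self-dual forms with polynomial coefficients. Fix a graded projection $\pi$ of the $\R^3$-valued polynomials onto $\cJ$. If $f$ is a harmonic polynomial, then
\begin{equation}\label{eq:Y}
Y_b(f)=f_{tt}e_b+\nabla f_t\times e_b+\nabla\partial_bf\ \in\cJ,\qquad Y_b(f)\cdot e_b=2f_{tt}.
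\end{equation}
Every harmonic polynomial is of the form $2f_{tt}$. If $f$ is $SO(3)$-invariant, then $Y_b(f)=\frac23f_{tt}e_b$ on $Z$. So each $t^pe_b$ is the restriction to $Z$ of an element of $\cJ$ of degree $p$.

Given a unit vector $n\in\R^3$, choose an oriented orthonormal basis $(n',n'',n)$ and put $\zeta=n'+in''$, $z=\zeta\cdot y$ and $y_n=n\cdot y$.

\begin{lemma}\label{lem:U}
For $N\geq100$ there is a triple $u=(u_1,u_2,u_3)$ of homogeneous harmonic polynomials of degree $N+1$ on $\R^3$ such that:
\begin{enumerate}
\item $\det Du$ is not identically zero;
\item for $n=e_1$ and for $n=e_2$, we have $u=y_n^{N-2}\re(z^3)\,e_3+O(|z|^4)$;
\item for each $\xi\in\{e_1,e_2,e_3\}$ there is an $n$ with $u=y_n^{N-1}\re(z^2)\,\xi+O(|z|^3)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $d=N+1$. It suffices to prescribe $(\zeta\cdot\nabla)^ju(n)$ and its conjugate, for $0\leq j\leq3$, at six pairwise nonparallel vectors $n$. The sixth is used to make $Du(n)$ invertible. Suppose these functionals satisfy a nontrivial linear relation, and apply it to $(w\cdot y)^d$ with $w\in\mathbb C^3$ null. We get $\sum_n(w\cdot n)^{d-3}p_n(w)=0$, where the $p_n$ are cubic forms which do not all vanish on the null conic.

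Parametrize the conic so that the $w\cdot n$ are quadratic polynomials with twelve distinct roots. Take a minimal linearly dependent set of $q$ nonzero summands, $2\leq q\leq6$. The Wronskian of any $q-1$ of them is the same nonzero polynomial up to a constant. It has degree at most $2d(q-1)$, and it is divisible by $(w\cdot n)^{d-1-q}$ for each of the $q$ vectors $n$. Hence $d\leq q(q+1)\leq42$, a contradiction.
\end{proof}

Put $\omega_a^0=\nabla u_a\in\cJ$. These forms vanish to order $N$ along $Z$ and are pointwise independent on a dense open set.

For a homogeneous harmonic polynomial $f(y)$ of degree $d\geq3$, define self-dual forms
\begin{equation}\label{eq:chi}
\chi(f,\theta\delta_0)=\frac{G}{d-1}\Hess(f)\,(t\theta+\theta\times y),\qquad
\chi(f,\theta\partial_v\delta_0)=\partial_v\chi(f,\theta\delta_0)-\chi(\partial_vf,\theta\delta_0).
\end{equation}
Extend this definition by linearity and by translation along $Z$. Then
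\begin{equation}\label{eq:dchi}
d\chi(f,S)=\nabla f\wedge\alpha_S^0 .
\end{equation}
It is enough to check this for $S=\theta\delta_0$. With $W=t\theta+\theta\times y$, it reads
$$\dv\chi=-\frac{2G}{|x|^2}\,\nabla f\cdot W,\qquad \partial_t\chi-\curl\chi=\frac{2G}{|x|^2}\big((y\cdot\theta)\nabla f-\nabla f\times W\big).$$
These follow from four identities, where $H=\Hess f$ is symmetric and traceless:
\begin{gather*}
Hy=(d-1)\nabla f,\qquad \curl(HW)=-H\theta,\\
H(y\times W)+Hy\times W+y\times HW=0,\qquad tW+y\times W=|x|^2\theta-(y\cdot\theta)y .
\end{gather*}

\subsection{Varying the Euclidean Metric}

Let $\mathbb B$ be the open unit ball, and fix distinct points $x_1,\dots,x_k\in Z\cap\mathbb B$. Let $\cS$ be the space of sources of order at most one supported at these points. Let $\cS_0\subset\cS$ consist of those which annihilate all polynomials of degree less than $3N$. For $S\in\cS_0$, Taylor expansion along $Z$ gives $\alpha^0_S=O(|x|^{-3-3N})$ and $\chi(u_a,S)=O(|x|^{-2-2N})$ at infinity.

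Let $h:\Lambda^+\to\Lambda^-$ be smooth and compactly supported in $\mathbb B\setminus\{x_j\}$. Denote by $\dot\omega_a$ the decaying closed form with anti-self-dual part $h\omega_a^0$. Let $\jet(h)$ be the collection of Taylor polynomials of degree less than $100$ of the $\dot\omega_a$ at the $x_j$. It lies in $(\cJ^{<100})^{3k}$. For $h\in\ker\jet$ and $\nu=(\nu^1,\nu^2,\nu^3)\in\cS_0^3$, put
\begin{equation}\label{eq:Qh}
Q_h(\nu)=\epsilon_{abc}\int_{\R^4}\Big(\dot\omega_a\wedge\alpha^0_{\nu^b}\wedge\alpha^0_{\nu^c}-2\chi(u_a,\nu^b)\wedge h^*F^0_{\nu^c}\Big).
\end{equation}
This will be the first variation of the interaction between dipoles.

\begin{proposition}\label{prop:flat}
The map $\jet$ is onto. Moreover, let $\mathcal T$ be either $\bigoplus_jT(x_j,I)$, or $\bigoplus_jT_0(x_j,R_j)$ with arbitrary $R_j\in SO(3)$. Then there is $h\in\ker\jet$ such that $Q_h$ is positive definite on $\mathcal T\cap\cS_0^3$.
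\end{proposition}
\begin{proof}
For $S$ supported at the $x_j$, Stokes' theorem gives $\langle S,\dot\omega_a\rangle=\int h\omega_a^0\wedge F_S^0$. A functional vanishing on the image of $\jet$ is thus a triple $(S_a)$ with $\omega_a^0\otimes F^0_{S_a}=0$ on $\mathbb B\setminus\{x_j\}$. Then each $F^0_{S_a}$ vanishes there, so the functional is zero.

For the second claim, put $\Xi(\nu)=\epsilon_{abc}\,\chi(u_a,\nu^b)\otimes F^0_{\nu^c}$. Consider the five half planes $\{z=0,\ y_n>0\}$ from items 2 and 3 of lemma \ref{lem:U}. All the $\omega^0_a$ vanish on them. We shall prove:
\begin{equation}\label{eq:claim}
\text{if $\nu_i\in\mathcal T$ and $\textstyle\sum_i\Xi(\nu_i)=0$ on these half planes in $\mathbb B$, then all $\nu_i=0$.}
\end{equation}
Granting this, separation of convex sets shows that some finite linear combination of components of $\Xi$, evaluated at points of the half planes, is positive definite on $\mathcal T$. Approximate the corresponding point masses by smooth sections $h$, with the sign dictated by \eqref{eq:Qh}. Then $\|h\omega^0_a\|_{L^1}\to0$, so $\jet(h)\to0$, and a correction tending to zero puts $h$ in $\ker\jet$. The first term in \eqref{eq:Qh} is then $O(\sum_a\|h\omega_a^0\|_{L^1})$, because $h$ stays away from the singularities of the $\alpha^0_{\nu^b}$. So $Q_h$ is eventually positive.

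To prove \eqref{eq:claim}, suppose that some $\nu_i\neq0$. Let $p\in\{0,1\}$ be the highest order occurring among the $\nu_i$, and move a point where it occurs to the origin. The order $p$ parts at the origin contribute to $\sum_i\Xi(\nu_i)$ a homogeneous term of degree $N-6-2p$. Everything else is smaller near the origin, because the other points contribute $O(|y|^{N-1-p})$ to $\chi$. We may therefore assume that each $\nu_i$ is supported at the origin and has pure order $p$. On a half plane we have
$$G\,\zeta\cdot(t\theta+\theta\times y)=\frac{\zeta\cdot\theta}{4\pi^2(t+iy_n)}.$$

Suppose $p=1$, so that $\nu_i=I\,(m_i\partial_t+\partial_{v_i})\delta_0$ with $v_i\in\R^3$. On a half plane from item 2 the Hessians of the $u_a$ vanish. There, by \eqref{eq:chi}, $\chi(u_a,\nu_i^b)$ is a fixed nonzero multiple of
$$\delta_{a3}\,y_n^{N-2}\re\big[(\zeta\cdot v_i)\,\zeta_b\,(t+iy_n)^{-1}\zeta\big].$$
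Since $e_3\times\zeta$ is a nonzero multiple of $n$, contracting $\sum_i\Xi(\nu_i)=0$ with $\bar\zeta$ gives $\sum_i(\zeta\cdot v_i)\,n_cF^0_{\nu_i^c}=0$. Let $e\perp n$. By \eqref{eq:F}, at $t=0$ the $e$-component of $n_cF^0_{\nu_i^c}$ is $\partial_e\partial_n\partial_{v_i}G$, a nonzero multiple of $e\cdot v_i$. Hence $\sum_i(e\cdot v_i)^2=0$. Using both $n=e_1$ and $n=e_2$, we get $v_i=0$.

In all cases we are left with $\nu_i=\mu_i\partial_t^p\delta_0$, where $\mu_i=(m_iI+w_i\times)R$. On the half plane of item 3 belonging to $\xi$, the form $\chi(u_a,\nu_i^b)$ is a fixed nonzero multiple of
$$\xi_a\,y_n^{N-1}\re\big[(\zeta\cdot\mu_ie_b)(t+iy_n)^{-p-1}\zeta\big].$$
The map $\theta\mapsto F^0_{\theta\partial_t^p\delta_0}(x)$ is injective for $x$ near $Z\setminus\{0\}$. So
$$0=\sum_i\epsilon_{abc}\,\xi_a\,(\zeta\cdot\mu_ie_b)\,\mu_ie_c=\Big(\sum_i\cof(\mu_i)\,\xi\Big)\times\zeta ,$$
where $\cof$ is the cofactor matrix. No nonzero real vector is parallel to $\zeta$, so $\sum_i\cof\mu_i=0$. But $\tr(\cof(\mu_i)R^{-1})=3m_i^2+|w_i|^2$. Thus all $\mu_i=0$, a contradiction.
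\end{proof}

\subsection{Linear Analysis on $X$}

Let $g$ be a smooth metric and $H^+$ its space of closed self-dual forms. Fix a point $o$, oriented coordinates centred at $o$ with $g(o)=g_E$, and frames of $\Lambda^\pm$ near $o$ which are orthogonal, of constant length and standard at $o$. Sources near $o$ are defined using the frame of $\Lambda^+$.

Fix also a closed coordinate ball $U$ away from this chart. Let $\Theta$ be the product of $H^+$ with a bump function supported in the interior of $U$. The wedge pairing between $H^+$ and $\Theta$ is perfect, and remains so for nearby metrics. Until section \ref{sec:orbits} the metric is never changed on $U$. When it changes elsewhere, we continue each element of $H^+$ by keeping its pairing with $\Theta$ fixed.

For each source $S$ there is a unique $\theta_S\in\Theta$ for which one can solve
\begin{equation}\label{eq:alpha}
d^+\alpha_S=-S^\flat+\theta_S .
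\end{equation}
It is determined by $\int\omega\wedge\theta_S=\langle S,\omega\rangle$ for $\omega\in H^+$. The solution is unique up to exact forms, as $b^1(X)=0$. We take $\alpha_S=PS$, where the operator $P$ is obtained from the Green operator of $d^+d^*$ and is then put in radial gauge on $U$. We write $F_S=d\alpha_S$ away from $U$ and the support of $S$.

\begin{definition}
A source is balanced if it annihilates $H^+$. Equivalently, $\alpha_S$ is an abelian instanton off the support of $S$.
\end{definition}

For a variation $\dot h$ supported away from $U$ and $S$, differentiating $\int\omega\wedge d\alpha_S=0$ with $\alpha_S$ held fixed gives
\begin{equation}\label{eq:var}
\langle S,\dot\omega\rangle=\int_X\dot h\omega\wedge F_S,\qquad\omega\in H^+ .
\end{equation}

\begin{lemma}\label{lem:kernel}
There is $d_\ell$, depending only on $\ell$, such that near $(o,o)$ the kernel of $P$ is a sum $P_1+P_2$ as follows. The kernel $P_1$ is a finite sum of terms $p(x,x')|x-x'|^{-2j}$ and $p(x,x')\log|x-x'|$, with $p$ polynomial of degree at most $d_\ell$, and
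$$|\partial_{x'}^IP_1|\lesssim|x-x'|^{-3-|I|},\qquad|\partial_{x'}^IP_2|\lesssim(|x|+|x'|)^{\ell+1}|x-x'|^{-3-|I|}.$$
\end{lemma}
\begin{proof}
By Hadamard's construction \cite[Section 17.4]{Ho}, the kernel is
$$\sigma^{-2}V_0\cdot(x-x')+V_1\log\sigma+V_2 ,$$
where $\sigma$ is the squared distance and the $V_i$ are smooth. Also $\sigma=|x-x'|^2+V_3(x-x',x-x')$, with $V_3$ smooth and $V_3(o,o)=0$. Expand $\sigma^{-2}$ and $\log\sigma$ to order $\ell$ in $V_3$, and replace each $V_i$ by its Taylor polynomial of degree $\ell$.
\end{proof}

We now fix the constants
$$N=3\ell+2d_\ell+200,\qquad b(\ell)=\dim\cJ^{<4N},$$
and assume from here on that $b^+\geq b(\ell)$.

\begin{lemma}\label{lem:jets}
After a $C^\infty$-small change of $g$, every homogeneous element of $\cJ^{<4N}$ is the leading term at $o$ of a form in $H^+$. There are then $\omega_1,\omega_2,\omega_3\in H^+$, with leading terms $\omega_a^0$, whose Taylor polynomials $\hat\omega_a$ of degree $N+\ell$ contain only spins at least $N+1-3\ell$.
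\end{lemma}
\begin{proof}
Consider the map $H^+\to\cJ^{<4N}$ obtained by applying $\pi$ to the Taylor polynomial at $o$. Choose a small perturbation, supported away from $o$ and $U$, which maximizes its rank. Suppose the map is not onto. Then its kernel contains some $\omega\neq0$, and its image is annihilated by a nonzero source $S$ at $o$ which factors through $\pi$. The top order part of $S$ does not annihilate $\cJ$, so the leading singularity of $F_S$ is nonzero. Hence $\omega\otimes F_S$ is not identically zero. By \eqref{eq:var} some variation has $\langle S,\dot\omega\rangle\neq0$, and this increases the rank. So the map is onto. Since leading terms lie in $\cJ$, the first claim follows.

Describe $g$ relative to $g_E$ by a bundle map with Taylor series $\sum_{i\geq1}h_i$. The term $h_i$ has spins at most $i+2\leq3i$. Let $\omega\in H^+$ have Taylor series $\sum_j\omega^j$, with $\omega^j$ of degree $N+j$ and $\omega^0=\omega_a^0$. Suppose that $\omega^i$ has spins at least $N+1-3i$ for $i<j$. Then $(\omega^j)^-=\sum_ih_i(\omega^{j-i})^+$ has spins at least $N+1-3j$. So the part of $\omega^j$ of lower spin is closed and self-dual. We remove it by subtracting an element of $H^+$, and continue up to $j=\ell$.
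\end{proof}

In particular $\hat\omega_a$ vanishes to order at least $N-3\ell>100$ along $Z$. We fix a complement $H'\subset H^+$ to the span of the $\omega_a$.

\section{Abelian Dipoles on $X$}\label{sec:dipoles}

Suppose that the $\omega_a$ vanish to order $100$ at finitely many points. For $\mathfrak{su}(2)$-valued sources of order at most three at these points, we define their interaction by
\begin{equation}\label{eq:K}
K(\nu,\nu')=\epsilon_{abc}\,q_a(\nu^b,\nu'^c),\qquad\text{where}\quad q_a(S,S')=\int_X\omega_a\wedge\alpha_S\wedge\alpha_{S'} .
\end{equation}
The integrals converge absolutely and $K$ is symmetric. If $S'$ is balanced, then $\omega_a\wedge d\alpha_{S'}=0$, so $q_a(S,S')$ is unchanged when an exact form is added to $\alpha_S$.

\subsection{A Small Cluster}

Let $\Gamma\subset SO(3)$ be the tetrahedral group. Its elements span the space of $3\times3$ matrices, and their sum is zero. Fix $k$ and the points $x_j\in Z\cap\mathbb B$. Proposition \ref{prop:flat} gives a section $h_*$ for $\bigoplus_jT(x_j,I)$, and a section $h_{\mathbf R}$ for $\bigoplus_jT_0(x_j,R_j)$ for each $\mathbf R\in\Gamma^k$. Choose a finite dimensional complement $\mathcal H$ to $\ker\jet$. Choose a compact domain $\Omega\subset\mathbb B\setminus\{x_j\}$ whose interior contains the supports of all these sections and of $\mathcal H$. Put
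$$\cV=\{h\in\ker\jet:\ \operatorname{supp}h\subset\Omega,\ \|h\|_{C^{\ell+1}}<1\}.$$
After scaling, $h_*$ and the $h_{\mathbf R}$ lie in $\cV$.

Let $\rho$ be small and $\eta=\rho^{\ell+1/2}$. We dilate the coordinates by $\rho^{-1}$ and multiply the metric by $\rho^{-2}$, so that $\mathbb B$ is the original ball of radius $\rho$. We normalize the $\omega_a$ so that their leading terms are still $\omega^0_a$.

\begin{proposition}\label{prop:cluster}
For small $\rho$ there are smooth metrics $g(h)$, $h\in\cV$, equal to $g$ outside $\Omega$, with the following properties.
\begin{enumerate}
\item In the original scale, $g(h)-g=O(\rho^{1/2})$ in $C^\ell$.
\item The forms $\omega_a$ of $g(h)$ vanish to order $100$ at the $x_j$. Among conformal structures equal to that of $g$ outside $\Omega$, this condition is cut out transversally, and the $g(h)$ form an open subset of its solutions.
\item The form $K$ and the jets at the $x_j$ of elements of $H^+$ are continuous in $h$, and analytic on finite dimensional slices of $\cV$.
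\item For $h$ near $h_*$, the form $K$ is uniformly positive on the balanced elements of $\bigoplus_jT(x_j,I)\cap\cS_0^3$. For $h$ near $h_{\mathbf R}$, it is positive on all nonzero balanced elements of $\bigoplus_jT_0(x_j,R_j)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $r=\max(1,|x|)$ on the chart and $r=\rho^{-1}$ outside it. Let $\varphi$ be an $SO(3)$-invariant cutoff for the chart, fixed in the original scale. Then
\begin{equation}\label{eq:hat}
|\omega_a|\lesssim r^N,\qquad|\omega_a-\varphi\hat\omega_a|\lesssim\rho^{\ell+1}r^{N+\ell+1},
\end{equation}
and the second bound holds with all derivatives on compact sets. In this proof $P$, $H^+$ and $\omega_a$ refer to $g$, and $\omega^h$ is the continuation of $\omega$ to the new metric.

\emph{Step 1: the metrics.} We look for $g(h)=g_{\eta(h+h')}$ with $h'\in\mathcal H$. Let $\mathcal R\sigma$ be the closed form which annihilates $\Theta$ and has anti-self-dual part $\sigma$. Then
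$$\omega^h=\omega+\eta\,\mathcal R\big((h+h')(\omega^h)^+\big).$$
Both $\mathcal R$ and $dP$ are pseudodifferential operators of order zero. On H\"older forms supported in $\Omega$, they converge locally to their Euclidean counterparts as $\rho\to0$, and their values are $O(r^{-4})$. So a Neumann series solves the equation, analytically in $h+h'$. The forms $\eta^{-1}(\omega_a^h-\omega_a)$ are $O(r^{-4})$ and converge to the $\dot\omega_a$ of $h+h'$, smoothly near the $x_j$.

Apply $\eta^{-1}\pi$ to the Taylor polynomials of degree less than $100$ of the $\omega_a^h$ at the $x_j$. As $\rho^{\ell+1}=o(\eta)$, this function of $(h,h')$ converges in $C^1$ to $\jet(h')$. The implicit function theorem gives a unique small zero $h'=h'(h)$, which tends to $0$ with $\rho$. The leading term at $x_j$ of a closed self-dual form solves a constant coefficient system close to the one defining $\cJ$. In degrees less than $100$, $\pi$ is injective on the solutions of this system. Hence the $\omega^h_a$ vanish to order $100$. This proves items 1 and 2. Item 3 follows, using the analogous Neumann series for $\alpha_S$.

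\emph{Step 2: the cancellation.} Let $T$ be a bounded family of sources of order at most one in $\mathbb B$, whose moments of each degree $d<q$ are $O(\rho^{q-d})$. Taylor expansion of the kernel gives, for $r\geq2$,
\begin{equation}\label{eq:decay}
|PT|+|P_1T|\lesssim r^{-3-q},\qquad|P_2T|\lesssim(\rho r)^{\ell+1}r^{-3-q}.
\end{equation}
For $T\in\cS$ and $r\leq2$ the same bounds hold with $r^{-3-q}$ replaced by $\max_j|x-x_j|^{-4}$.

Let $S_0,S_0'\in\cS_0$. The form $P_1S_0$ is a sum of $SO(3)$-invariant functions times polynomial $1$-forms of degree at most $d_\ell+1$. So it has spins at most $d_\ell+2$. Since $N+1-3\ell>2d_\ell+4$, the integral of $\varphi\hat\omega_a\wedge P_1S_0\wedge P_1S_0'$ is zero. By \eqref{eq:decay} with $q=3N$,
\begin{equation}\label{eq:cancel}
\int\varphi\hat\omega_a\wedge PS_0\wedge PS_0'=O(\rho^{\ell+1})=o(\eta).
\end{equation}

\emph{Step 3: balanced sources.} Let $S\in\cS$ be bounded and balanced for $g(h)$. Suppose that either $S\in\cS_0$ or $S$ has order zero. We claim that $S=S_0+O(\eta)$ with $S_0\in\cS_0$. Only the second case needs proof. For $p<3N$, lemma \ref{lem:jets} and the remarks after \eqref{eq:Y} give an element of $H^+$ which is bounded on $\mathbb B$ and equals $t^pe_b+O(\rho^{4N-p})$ on $Z\cap\mathbb B$. Its continuation differs from it by $O(\eta)$ and is annihilated by $S$. So the moments of $S$ of degree less than $3N$ are $O(\eta)$, as claimed.

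Let $\alpha$ be the potential of $S$ for $g(h)$. In terms of $g$ it satisfies
$$d^+\alpha=-(S+\sigma)^\flat,\qquad\sigma^\flat=-\eta(h+h')^*d^-\alpha .$$
Thus $S+\sigma$ annihilates $H^+$, and $\alpha=P(S+\sigma)$ up to an exact form. It follows that $\eta^{-1}\sigma^\flat=-h^*F^0_{S_0}+o(1)$.

Choose a bounded smooth $1$-form $\tau$, supported in $\mathbb B$, such that the source $T$ defined by
$$T^\flat=\eta^{-1}(S+\sigma-S_0)^\flat+d^+\tau$$
annihilates $\ker\pi$ in degrees less than $2N$. This is possible for $g_E$, since $d$ is injective on $\ker\pi$, and therefore also for small $\rho$. Let $\omega=\omega^0+\rho\omega^1+\dots$ be an element of $H^+$ with leading term of degree $d<2N$. Then
$$\langle T,\omega\rangle=-\eta^{-1}\langle S_0,\omega\rangle=O(\eta^{-1}\rho^{3N-d})=O(\rho^{2N-d}).$$
The leading term is arbitrary in $\cJ$. So downward induction on $d$ shows that all moments of $T$ of degree $d<2N$ are $O(\rho^{2N-d})$. Up to an exact form we therefore have
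$$\alpha=PS_0+\eta\beta,\qquad\beta=PT+\tau ,$$
where $|\beta|\lesssim r^{-3-2N}$ for $r\geq2$, and $|\beta|\lesssim\max_j|x-x_j|^{-4}$ for $r\leq2$. Away from the $x_j$, locally $d^+\beta=h^*F^0_{S_0}+o(1)$.

\emph{Step 4: the limit.} For two such sources $S,S'$, the bounds above and \eqref{eq:cancel} give
$$\eta^{-1}q_a(S,S')=\int\frac{\omega_a^h-\varphi\hat\omega_a}{\eta}\wedge PS_0\wedge PS_0'+\int\omega_a^h\wedge(PS_0\wedge\beta'+\beta\wedge PS_0')+o(1).$$
Along any sequence $\rho\to0$ we may pass to a subsequence on which the data converge. We take limits using \eqref{eq:hat}, \eqref{eq:decay} and the vanishing of $\omega_a^h$ and $\hat\omega_a$ at the $x_j$. The first integral tends to $\int\dot\omega_a\wedge\alpha^0_{S_0}\wedge\alpha^0_{S_0'}$. In the limit of the second we use \eqref{eq:dchi} and Stokes' theorem:
$$\int\omega_a^0\wedge\alpha^0_{S_0}\wedge\beta'=-\int\chi(u_a,S_0)\wedge h^*F^0_{S_0'} .$$
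There are no boundary terms, because $\chi$ decays and vanishes to high order at the $x_j$.

Hence $\eta^{-1}K(\nu,\nu)\to Q_h(\nu_\infty)$ along convergent sequences of unit vectors $\nu$ in either of the spaces in item 4. The limit $\nu_\infty$ is a unit vector in the corresponding $\mathcal T\cap\cS_0^3$. Item 4 now follows from proposition \ref{prop:flat}.
\end{proof}

From now on $\rho$ is fixed. By a \emph{germ} we mean a germ of a closed self-dual form at the points $x_j$.

\begin{corollary}\label{cor:germs}
At each $x_j$, every homogeneous polynomial form of degree less than $100$ which is closed and self-dual for $g(x_j)$ is the leading term of a germ. Given $h$ and germs $J_1,J_2,J_3$, there are metrics $g_\lambda=g(h)+O(\lambda^2)$ in $C^\infty$, equal to $g$ outside $\Omega$, for which $\omega_a-\lambda^2J_a$ vanishes to order $100$ at the $x_j$.
\end{corollary}
\begin{proof}
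By Step 1, $\pi$ is injective on the $99$-jets of germs, and varying $h'$ makes their images under $\pi$ arbitrary. The first claim follows by counting dimensions, and the second from the inverse function theorem.
\end{proof}

\subsection{Balancing}

We use B\'ar\'any's colourful Carath\'eodory theorem \cite{Ba}: if $0$ lies in the convex hull of each of $d+1$ subsets of $\R^d$, then it lies in the convex hull of $d+1$ points, one taken from each subset.

Given rotations $R_j$ with $R_1=\dots=R_6=I$, put $\mathbb T=\bigoplus_jT(x_j,R_j)$, and let $v_j:\mathbb T\to\R^4$ be the translation components. Let $\mathbb T'\subset\mathbb T$ consist of the elements whose part at $x_1,\dots,x_6$ is a multiple of $\sum_{j\leq6}I\delta_{x_j}$. Let $E\subset\mathbb T'$ be the subspace of balanced elements. A quadratic form on $\mathbb T$ is called \emph{harmonic} if it equals $\sum_jL_j(v_j)$ with each $L_j$ traceless.

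\begin{proposition}\label{prop:balance}
There are $k_1,i_1$, depending only on $\ell$ and $b^+$, such that for $k\geq k_1$ one can find $h\in\cV$, a harmonic quadratic form $L$ and a source $\nu_0=\sum_jm_jR_j\delta_{x_j}\in E$, with all $m_j>0$, for which:
\begin{enumerate}
\item $K(\nu_0,\nu_0)=0$;
\item the sources $R_j\delta_{x_j}$ with $j>6$ span $(H'\otimes\R^3)^*$;
\item $K+L$ is nondegenerate on $E$;
\item $K+L$ is positive definite on a subspace of $\bigoplus_{j>6}T(x_j,R_j)$ of codimension at most $i_1$ in $\mathbb T$.
\end{enumerate}
\end{proposition}
\begin{proof}
As $\cV$ is convex, any polynomial in the data of item 3 of proposition \ref{prop:cluster} which is nonzero somewhere is nonzero on an open dense subset of $\cV$. Let $V=(H'\otimes\R^3)^*$ and $d=\dim V$. Among the $x_j$ with $j>6$ choose $2d(d+1)$ disjoint groups of $b^+$ points.

\emph{Step 1: evaluation of $H'$ on each group is injective for an open dense set of $h$.} Take $h$ which maximizes the rank for one group. Suppose that $\omega\neq0$ is in the kernel. By dimension count, some nonzero source $S$ of order zero on the group annihilates $H'$. Maximality implies that $\langle S,\dot\omega\rangle=0$ for all variations which preserve the vanishing of the $\omega_a$. By \eqref{eq:var} there are sources $S_a$ at the $x_j$ with
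$$\omega\otimes F_S+\omega_a\otimes F_{S_a}=0\quad\text{in the interior of }\Omega .$$
On some ball in $\Omega$ the $\omega_a$ are independent and $F_S$ has no zeros. Write $\omega=c_a\omega_a$ there. Then $c_aF_S=-F_{S_a}$ is closed, so $dc_a\wedge F_S=0$. A nonzero anti-self-dual form is nondegenerate, so the $c_a$ are constant. By unique continuation $\omega$ is in the span of the $\omega_a$, a contradiction.

\emph{Step 2: the rotations.} Take such an $h$ near $h_*$. We select sources $R_j\delta_{x_j}$, $R_j\in\Gamma$, in rounds, so that the convex cone they generate in $V$ is always a linear subspace $V_0$. Suppose that $V_0\neq V$. By Step 1, each unused group contains a point $x$ for which some $R\delta_x$, $R\in\Gamma$, is nonzero in $V/V_0$. The nonzero images of these sources sum to zero. B\'ar\'any's theorem, applied with at most $d+1$ unused groups, gives a positive relation among nonzero images coming from distinct points. Adding these sources enlarges $V_0$ to a bigger linear subspace. After at most $d$ rounds $V_0=V$.

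Doing this twice gives two disjoint collections, each of which positively spans $V$. So they carry balanced sources $\nu_1$ and $\nu_2$ with positive coefficients. At all other points put $R_j=I$.

\emph{Step 3: the signs.} By Cramer's rule, $\nu_1$ and $\nu_2$ extend to balanced elements of $\bigoplus_jT_0(x_j,R_j)$ which depend analytically on $h\in\cV$. Near $h_{\mathbf R}$ we have $K(\nu_l,\nu_l)>0$ wherever $\nu_l\neq0$. So after a small change of our $h$, both numbers $K(\nu_l,\nu_l)$ are nonzero.

Multiplying a whole collection on the right by $R\in\Gamma$ preserves balancing and positive spanning. The number $K(\nu_lR,\nu_lR)$ is linear in $R\in SO(3)$, so its sum over $\Gamma$ is zero. After rotating the two collections we may thus assume that $K(\nu_1,\nu_1)>0>K(\nu_2,\nu_2)$.

Small positive masses at the remaining points can be balanced by the two collections. Hence $K(\nu,\nu)$ takes both signs on the convex cone of sources $\sum_jm_jR_j\delta_{x_j}\in E$ with all $m_j>0$. This property and item 2 persist under small changes of $h$.

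\emph{Step 4: nondegeneracy.} Let $\mathbf R$ now denote the final rotations. Consider the determinant of the quadratic form
$$(\nu,\psi)\longmapsto(K+L)(\nu,\nu)+\langle\nu,\psi\rangle\quad\text{on }\ \mathbb T'\oplus(H'\otimes\R^3).$$
When item 2 holds, this determinant is nonzero exactly when item 3 holds. Take a parameter near $h_{\mathbf R}$ at which item 2 holds, and choose $L$ to minimize the corank of $K+L$ on $E$. Then all harmonic quadratic forms vanish on the kernel, so all the $v_j$ vanish on it. But $K+L=K$ is positive on nonzero balanced elements with all $v_j=0$. So the kernel is zero.

The determinant is therefore not identically zero, and we can make it nonzero with $L$ arbitrarily small and $h$ arbitrarily close to the parameter of Step 3. That step now provides $\nu_0$. Finally, item 4 follows from the first half of item 4 of proposition \ref{prop:cluster}. Indeed, the number of points in the two collections, of moment conditions and of balancing conditions is bounded in terms of $\ell$ and $b^+$.
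\end{proof}

From now on $g$ denotes this metric $g(h)$.

\subsection{A Model for the Obstruction}

Near each $x_j$ we now use normal coordinates and the frame of $\Lambda^+$ which is parallel along rays from $x_j$. This does not change the spaces $T(x_j,R_j)$. We consider sources $\nu=\sum_jm_j'R_j'\delta_{x_j'}$ near $\nu_0$. Let $\mathcal C$ be the slice $R_1'=I$, which has dimension $8k-3$. Let $\tilde\nu$ be the Taylor expansion of $\nu$ to order three in the $x_j'-x_j$. It is a source of order three at the $x_j$.

Given germs $J=(J_1,J_2,J_3)$, define a map $f_J$ with values in $\R^{3b^+}$, whose components are
\begin{equation}\label{eq:model}
\langle\tilde\nu^a,\omega\rangle\quad(\omega\text{ in a basis of }H'),\qquad f^{ia}=\langle\tilde\nu^a,J_i\rangle+\tfrac12\epsilon_{abc}\,q_i(\tilde\nu^b,\tilde\nu^c).
\end{equation}
We write $\mathbf f$ for the matrix $(f^{ia})$. It satisfies $\mathbf f(\nu R)=\mathbf f(\nu)R$ for $R\in SO(3)$.

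\begin{proposition}\label{prop:cusp}
There are $k_0,i_0$, depending only on $\ell$ and $b^+$, such that for $k\geq k_0$ the following holds with some $i\leq i_0$. Let $D\subset\R^{8k-3}$ be the closed ball of radius $3$, and let
$$f_0(p,s,u_+,u_-)=\big(p,\ s^3-s+|u_+|^2-|u_-|^2\big),\qquad p\in\R^{3b^+-1},\ s\in\R,\ u_-\in\R^i .$$
For small $\kappa>0$ there are germs $J_\kappa$, bounded in a finite dimensional space, and embeddings $\iota_\kappa:D\to\mathcal C$ such that $\kappa^{-3}f_{J_\kappa}\circ\iota_\kappa\to f_0$ uniformly, in fixed linear coordinates on $\R^{3b^+}$. The image of $\iota_\kappa$ lies within $O(\kappa)$ of $\nu_0$, and its inverse has Lipschitz constant $O(\kappa^{-3})$.
\end{proposition}
\begin{proof}
Split $f_J$ into $\tr\mathbf f$ and the remaining components $p$, which consist of the traceless part of $\mathbf f$ and the pairings with $H'$. We build $J$ as a sum of several terms. By \eqref{eq:Y} and corollary \ref{cor:germs}, we can add to $J$ a germ vanishing to order $d\leq3$ at $x_j$ which changes $\tr\mathbf f$, to leading order, by any harmonic polynomial of degree $d$ in $x_j'-x_j$.

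\emph{Step 1: a critical zero.} The functional $\nu\mapsto-K(\nu,\nu_0)$, on sources of order at most three, is a triple of $3$-jets of self-dual forms. It vanishes when $\nu^\flat=d^+\tau$ with $\tau$ supported at the $x_j$, because $\alpha_\nu$ is then exact off these points. So the jets are formally closed, and by corollary \ref{cor:germs} they are the jets of germs $J^{(0)}$. For $J=J^{(0)}$, since $K(\nu_0,\nu_0)=0$,
$$\tr\mathbf f=\tfrac12K(\tilde\nu-\nu_0,\tilde\nu-\nu_0).$$
This function has a critical zero at $\nu_0$ with Hessian $K$. Differentiating along $\nu_0R$ shows that $\mathbf f(\nu_0)$ is symmetric and traceless.

Let $C$ be a symmetric traceless matrix and $j\leq6$. There is a triple of germs at $x_j$ with value $C$ and vanishing first covariant derivative. It contributes $m_j'CR_j'+O(|x_j'-x_j|^2)$ to $\mathbf f$, and so keeps $\nu_0$ a critical zero of the trace. We add such a term at $x_1$ to make $\mathbf f(\nu_0)=0$. It does not affect the Hessian on $E$ or on $\bigoplus_{j>6}T(x_j,R_j)$. We also add terms vanishing to second order which add $L$ to the Hessian. Now $f_J(\nu_0)=0$.

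\emph{Step 2: a nondegenerate critical zero.} Choose invertible symmetric traceless matrices $C_1,\dots,C_6$ which span all symmetric traceless matrices and have sum zero. Add to $J$ a large multiple $\Lambda$ of the corresponding terms at $x_1,\dots,x_6$. Since $m_1=\dots=m_6=:m$, we still have $f_J(\nu_0)=0$.

Write $R_j'=\exp(w_j\times)$ for $j\leq6$, so that $w_1=0$ on $\mathcal C$. The Hessian of $\tr\mathbf f$ changes by $\Lambda H_1$, where
$$H_1=\sum_{j\leq6}\big(m\,w_j\cdot C_jw_j+L_j'(v_j)\big).$$
We can make the $L_j'$ nondegenerate by choosing their traceless parts. After division by $\Lambda$, the derivative of the traceless part of $\mathbf f$ tends to
$$\sum_{j\leq6}C_j\big(\delta m_j\,I+m\,w_j\times\big).$$
The antisymmetric part of this is a nonzero multiple of $\sum_jC_jw_j$, and the $\delta m_j$ make its symmetric part arbitrary. Together with item 2 of proposition \ref{prop:balance}, this shows that $p$ is a submersion at $\nu_0$ for large $\Lambda$.

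So $\mathcal Y=\{p=0\}\subset\mathcal C$ is smooth near $\nu_0$. Its tangent space is within $O(\Lambda^{-1})$ of a fixed space $E\oplus E_1$, where $E_1$ projects isomorphically onto
$$\{(w_2,\dots,w_6,v_1,\dots,v_6):\ \textstyle\sum_jC_jw_j=0\}.$$
The form $H_1$ is nondegenerate on $E_1$. Indeed, a vector in its kernel has $v_j=0$ and $w_2=\dots=w_6=w$, and then $C_1w=0$. On the other hand, $E$ lies in the kernel of $H_1$ on all of $\mathbb T$. Hence the Hessian of $\tr\mathbf f|_{\mathcal Y}$ has the block form
$$\begin{pmatrix}(K+L)|_E+O(\Lambda^{-1})&O(1)\\O(1)&\Lambda H_1|_{E_1}+O(1)\end{pmatrix}.$$
We fix $\Lambda$ so large that this form, which we call $H_2$, is nondegenerate. Its negative index is at most $i_1$, by item 4 of proposition \ref{prop:balance}.

\emph{Step 3: a cusp.} Choose $q=i_1+3b^++1$ of the points $x_j$. Consider the forms $H_2+L''$ on $T_{\nu_0}\mathcal Y$, where $L''$ is harmonic and involves only these points. They can all be realized without changing the $1$-jet of $f_J$ at $\nu_0$, and they have index at most $i_0:=i_1+4q$. Some have index greater than $i_1$: take a very negative direction at each of the $q$ points. So some are degenerate.

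Choose one of minimal positive corank. Since $H_2$ is nondegenerate, some $v_j$, with $j$ among the chosen points, is nonzero on its kernel. Suppose the kernel has dimension at least two. Then it contains $e\neq0$ and $e'$ with $v_j(e')\notin\R v_j(e)$. There is a traceless form on $\R^4$ which has $v_j(e)$ in its kernel and is nonzero on $v_j(e')$. Adding a small multiple of it lowers the corank but keeps $e$ in the kernel, a contradiction. So the kernel is a line $\R e$, with $v_j(e)\neq0$.

Adding a harmonic cubic at $x_j$, we make the third derivative of $\tr\mathbf f|_{\mathcal Y}$ along $e$ nonzero. This function now has an $A_2$ singularity. Consider the two parameter deformation of $J$ given by harmonic polynomials of degrees zero and one at $x_j$. To first order, the first parameter changes the value at $\nu_0$. The second fixes that value and changes the derivative along $e$. So this deformation is versal.

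By the splitting lemma and the versality theorem \cite{AGV}, there are coordinates $(c_0,c_1)$ on the parameter plane, and coordinates $(p,s,u_+,u_-)$ on $\mathcal C$ depending smoothly on them, in which
$$\tr\mathbf f=s^3+c_1s+c_0+|u_+|^2-|u_-|^2+p\cdot O\big(|(p,s,u_\pm)|+|c_0|+|c_1|\big).$$
The form of the last term comes from $d\tr\mathbf f(\nu_0)=0$ at $c_0=c_1=0$. Take $c_0=0$ and $c_1=-\kappa^2$, and scale $(p,s,u_\pm)$ by $(\kappa^3,\kappa,\kappa^{3/2})$.
\end{proof}

\subsection{Filling in the Dipoles}

Put $\lambda=\kappa^{10}$, and use the metric $g_\lambda$ which corollary \ref{cor:germs} associates with $J_\kappa$. Let $\nu\in\iota_\kappa(D)$. Let $r$ be the distance to the nearest centre $x_j'$, and put $w=(r^2+\lambda^2)^{1/2}$.

Take normal coordinates at $x_j'$ in which the frame of $\Lambda^+$ is standard at the origin. By Hadamard's expansion, $\alpha_\nu=\alpha_j^0+\beta_j$, where $\alpha^0_j$ is the Euclidean dipole and $|\nabla^i\beta_j|\lesssim r^{-1-i}$. Let $B_j$ be the corresponding instanton \eqref{eq:BPST}. Let $\varphi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $r_0$ be small and fixed. Define
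\begin{equation}\label{eq:approx}
A_0=\lambda^2\alpha_\nu+\sum_j\Big(\varphi(r/r_0)\,(B_j-\lambda^2\alpha^0_j)-\varphi(r/\lambda)\,\lambda^2\beta_j\Big),
\end{equation}
where the $j$-th term is supported near $x_j'$. For $r\leq\lambda$ this equals $B_j$. So it defines a smooth connection of charge $k$, on a bundle trivialized away from the centres.

\begin{lemma}\label{lem:error}
We have $|F_{A_0}^+-\lambda^2\theta_\nu|\lesssim\lambda^4w^{-4}$, and each covariant derivative costs a factor $w^{-1}$.
\end{lemma}
\begin{proof}
The metric is $g_E+O(r^2)$. For $r\leq2\lambda$ we have $|F_{B_j}|\lesssim\lambda^{-2}$ and $|\nabla^i(A_0-B_j)|\lesssim\lambda^{1-i}$, so the error is $O(1)$. For $2\lambda\leq r\leq r_0$ we have $d^+\alpha_\nu=0$, so
$$F^+_{A_0}=\big(d(B_j-\lambda^2\alpha_j^0)+\tfrac12[B_j\wedge B_j]\big)^++O(\lambda^4r^{-4}).$$
The form in brackets is $O(\lambda^4r^{-6})$ and is anti-self-dual for $g_E$, which gives the bound. For $r\geq r_0$ the error is $O(\lambda^4)$.
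\end{proof}

\section{The Gluing Theorem}\label{sec:gluing}

Let $\mathfrak g_*$ be the fibre of the adjoint bundle at the centre of $U$. Given a connection $A$ and $\theta\in\Theta\otimes\mathfrak g_*$, radial parallel transport in $U$ turns $\theta$ into an adjoint valued form $\theta_A$. We solve the gauge invariant equation
\begin{equation}\label{eq:ext}
(F_A-\theta_A)^+=0,
\end{equation}
and then compute the obstruction $\theta$. All constants in this section are independent of $\kappa$ and $\nu$.

\subsection{Weighted Spaces and the Linear Problem}

Let $\|\cdot\|_{j,\beta}$ be the supremum over $x\in X$ of $w(x)^\beta$ times the scale invariant $C^{j,1/2}$ norm on a ball about $x$ of radius a small fixed multiple of $w(x)$. Derivatives are taken with $A_0$, whose curvature is uniformly bounded at this scale, with all derivatives.

\begin{proposition}\label{prop:linear}
For small $\kappa$ the operator $(a,\theta)\mapsto d_{A_0}^+a-\theta$ has a right inverse, continuous in $\nu$, which satisfies
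$$\|a\|_{1,2}+|\theta|\lesssim\|d_{A_0}^+a-\theta\|_{0,3}.$$
\end{proposition}
\begin{proof}
Take $a=d_{A_0}^*\xi$ with $\xi$ self-dual and orthogonal to $\Theta\otimes\R^3$. The operator $(\xi,\theta)\mapsto e=d^+_{A_0}d_{A_0}^*\xi-\theta$ has index zero. By the Schauder estimates it suffices to prove that
$$\sup w|\xi|+|\theta|\lesssim\sup w^3|e| .$$

The Weitzenb\"ock formula, Kato's inequality and lemma \ref{lem:error} give, near the centres,
$$d^*d|\xi|\lesssim|e|+(1+\lambda^2w^{-2})|\xi| .$$
For a small fixed $r_1$ we have $d^*d\,w^{-1}\geq\frac12w^{-3}$ on $\{r\leq r_1\}$. The maximum principle then yields
$$\sup w|\xi|\lesssim\sup w^3|e|+\sup_{r\geq r_1}|\xi| .$$

If the estimate failed along a sequence $\kappa\to0$, we would therefore obtain a nonzero limit $(\xi,\theta)$ with $d^+d^*\xi=\theta$ on $X\setminus\{x_j\}$ and $|\xi|\lesssim r^{-1}$. Such singularities are removable. Pairing with $H^+$ gives $\theta=0$. Then $\xi\in H^+\otimes\R^3$ is orthogonal to $\Theta\otimes\R^3$, so $\xi=0$, a contradiction.
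\end{proof}

\subsection{The Nonlinear Problem and its Obstruction}

\begin{proposition}\label{prop:glue}
For small $\kappa$ there are irreducible solutions $(A,\theta)=(A_0+a,\lambda^2\theta_\nu+\theta')$ of \eqref{eq:ext}, continuous in $\nu\in\iota_\kappa(D)$, with $\|a\|_{1,2}+|\theta'|\lesssim\lambda^3$. The linearization of \eqref{eq:ext} is onto at these solutions. Moreover,
\begin{equation}\label{eq:obstruction}
\Big(\lambda^{-2}\!\int\omega\wedge\theta^a,\ \ \lambda^{-4}\!\int\omega_i\wedge\theta^a\Big)=f_{J_\kappa}(\nu)+O(\kappa^4),
\end{equation}
where $\omega$ runs over the basis of $H'$.
\end{proposition}
\begin{proof}
The equation is
$$d_{A_0}^+a-\theta'=-(F_{A_0}^+-\lambda^2\theta_\nu)-\tfrac12[a\wedge a]^++(\theta_A-\theta).$$
In the norm $\|\cdot\|_{0,3}$ the first term on the right is $O(\lambda^3)$, by lemma \ref{lem:error}. The second comes from a bilinear map of norm $O(\lambda^{-1})$. Since $A_0$ is in radial gauge on $U$, the third is $O(|\theta|\,\|a\|_{1,2})$. On a ball of radius $C\lambda^3$ the last two terms have Lipschitz constant $O(\lambda^2)$. Proposition \ref{prop:linear} and the contraction principle give the solution, its continuity and the surjectivity. The connection is irreducible because it is close to a BPST instanton near each centre.

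For \eqref{eq:obstruction}, let $X_\kappa$ be the complement of the balls of radius $C\kappa$ about the $x_j$, with $C$ so large that the centres lie in the balls of half that radius. On $X_\kappa$,
$$|A-\lambda^2\alpha_\nu|\lesssim\lambda^4r^{-5}+\lambda^3r^{-2}\lesssim\lambda^3r^{-2},\qquad|\alpha_\nu-\alpha_{\tilde\nu}|\lesssim\kappa^4r^{-7}+\lambda^2 ,$$
where $\alpha_{\tilde\nu}$ is computed with $g$. Let $\omega$ be closed and self-dual for $g_\lambda$. Wedge \eqref{eq:ext} with $\omega$ and integrate over $X_\kappa$. Using \eqref{eq:alpha}, and Stokes' theorem for $A-\lambda^2\alpha_\nu$, we get
$$\int\omega\wedge\theta^a=\lambda^2\langle\nu^a,\omega\rangle+\tfrac12\epsilon_{abc}\int_{X_\kappa}\omega\wedge A^b\wedge A^c+O\Big(\lambda^3\kappa\sup_{\partial X_\kappa}|\omega|+\lambda^5\Big).$$

If $\omega\in H'$, the quadratic term is $O(\lambda^4\kappa^{-2})$. Replacing $\nu$ by $\tilde\nu$ and $g_\lambda$ by $g$ changes $\langle\nu^a,\omega\rangle$ by $O(\kappa^4)$. This gives the first group of components.

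If $\omega=\omega_i$, then $|\omega|\lesssim\lambda^2+r^{100}$ on $X_\kappa$, and $\kappa^{100}=\lambda^{10}$. So the error term is $O(\lambda^5)$, and
$$\langle\nu^a,\omega_i\rangle=\lambda^2\big(\langle\tilde\nu^a,J_i\rangle+O(\kappa^4)\big).$$
In the quadratic term we make four replacements:
\begin{itemize}
\item $A$ by $\lambda^2\alpha_\nu$, at a cost $O(\lambda^5)$;
\item $\omega_i$ by the corresponding form for $g$, at a cost $O(\lambda^6\kappa^{-2})$;
\item $\alpha_\nu$ by $\alpha_{\tilde\nu}$, at a cost $O(\lambda^4\kappa^4)$;
\item $X_\kappa$ by $X$, at a cost $O(\lambda^4\kappa^{90})$.
\end{itemize}
What remains is $\frac12\lambda^4\epsilon_{abc}\,q_i(\tilde\nu^b,\tilde\nu^c)$, as required.
\end{proof}

\section{Passing to Gauge Orbits}\label{sec:orbits}

Let $\cM$ be the set of gauge orbits of irreducible $C^{1,1/2}$ solutions $(A,\theta)$ of \eqref{eq:ext} at which the linearization is onto. Modulo gauge, this linearization is the usual deformation operator, augmented by $3b^+$ variables and changed by a compact operator. So $\cM$ is a smooth manifold of dimension $8k-3$. It is orientable, since the determinant line of the deformation operator is trivial over $\cB^*_k$ \cite[Section 5.4]{DK}.

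The variable $\theta$ is a section of an oriented bundle of rank $3b^+$ over $\cM$. If the metric is regular, this section is transverse to zero and its zero set is $M_k$. All of this also makes sense for $C^\ell$ metrics.

Composing $\iota_\kappa$ with the construction of proposition \ref{prop:glue} gives a continuous map $\gamma:D\to\cM$. By \eqref{eq:obstruction} and proposition \ref{prop:cusp}, in suitable trivializations $\gamma^*\theta\to f_0$ uniformly as $\kappa\to0$. We shall not need $\gamma$ to be injective. The following weaker statement is enough.

\begin{lemma}\label{lem:fibres}
The fibres of $\gamma$ have diameter $O(\kappa^7)$.
\end{lemma}
\begin{proof}
Suppose that $\nu$ and $\nu'$ give gauge equivalent connections. Outside small fixed balls about the $x_j$ both connections are $O(\lambda^2)$, so there the gauge transformation acts as a constant $R\in SO(3)$ up to $O(\lambda^2)$. Comparing curvatures gives $F_\nu-F_{\nu'R}=O(\lambda)$ on this region, and we may compute these fields with $g$.

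By unique continuation, the restriction of a field to this region determines its poles. So $\nu\mapsto F_\nu$ is an injective immersion near the orbit $\nu_0\,SO(3)$. Hence $\nu-\nu'R=O(\lambda)$. Both $\nu$ and $\nu'$ lie in the slice, so $R=I+O(\lambda)$ and $\nu-\nu'=O(\lambda)$. Finally $\lambda\kappa^{-3}=\kappa^7$.
\end{proof}

The zero set $\Sigma_0$ of $f_0$ is cut out transversally. In the interior of $D$ it contains the two spheres
$$S_-=\Sigma_0\cap\{u_+=0,\ -1\leq s\leq0\},\qquad S_+=\Sigma_0\cap\{u_-=0,\ 0\leq s\leq1\}.$$
The first has dimension $i$ and the second has the complementary dimension. They meet transversally in $\Sigma_0$, at the origin only. We orient $S_-$ as a boundary in $D$.

\begin{lemma}\label{lem:top}
There is $\varepsilon>0$, depending only on $f_0$, with the following property. Let $\cM$ be an oriented manifold of the same dimension as $D$, and let $\theta$ be a section of an oriented bundle of rank $3b^+$ which is transverse to zero. Let $\gamma:D\to\cM$ be continuous, with fibres of diameter less than $\varepsilon$, and suppose that $|\gamma^*\theta-f_0|<\varepsilon$ in some trivialization. Then there are rational homology classes $\mathbf x,\mathbf y$ of $\theta^{-1}(0)$, carried by $\gamma(D)$, such that $\mathbf x$ has degree $i$, $\mathbf x\cdot\mathbf y=\pm1$, and $\mathbf x$ vanishes in $H_i(\cM;\Q)$.
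\end{lemma}
\begin{proof}
Cover $\gamma(D)$ by open sets whose preimages have diameter less than $\varepsilon$. A partition of unity gives a map $\varpi$, from a neighbourhood of $\gamma(D)$ to $\R^{8k-3}$, with $|\varpi\circ\gamma-\mathrm{id}|<\varepsilon$. Let $\mathcal W\subset\gamma(D)$ be the open set of points outside $\gamma(\partial D)$ at which the local degree $\deg\gamma$ is nonzero.

Let $\xi_\pm$ be the Thom classes of $S_\pm$ in $\Sigma_0$, pulled back to a tubular neighbourhood of $\Sigma_0$. For small $\varepsilon$, the map $\varpi$ sends $\theta^{-1}(0)\cap\gamma(D)$ close to $\Sigma_0$, and it sends $\gamma(\partial D)$ close to $\partial D$. Hence $\varpi^*\xi_\pm$ are compactly supported classes on the manifold $\Sigma=\theta^{-1}(0)\cap\mathcal W$. Let $\mathbf x$ and $\mathbf y$ be the Poincar\'e duals of $(\deg\gamma)\,\varpi^*\xi_-$ and $\varpi^*\xi_+$.

Let $\tau$ be the Thom class of the bundle. Let $c$ be either $\varpi^*\xi_+$ or a class in $H^i(\cM;\Q)$. Up to sign,
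$$\langle c,\mathbf x\rangle=\big\langle\theta^*\tau\cup\varpi^*\xi_-\cup c,\ (\deg\gamma)[\mathcal W]\big\rangle=\big\langle\gamma^*(\theta^*\tau\cup\varpi^*\xi_-\cup c),\ [D,\partial D]\big\rangle .$$
Deform $\gamma^*\theta$ linearly to $f_0$, and $\varpi\circ\gamma$ linearly to the identity. The supports stay away from $\partial D$. So the last number is $\pm S_-\cdot S_+=\pm1$ in the first case, and $\pm\langle\gamma^*c,[S_-]\rangle=0$ in the second.
\end{proof}

\begin{proof}[Proof of theorem \ref{Main}]
Fix $k\geq k_0$ and a nonempty open set $\mathcal O$ of $C^\ell$ metrics. Start from a smooth metric in $\mathcal O$. Make the perturbation in lemma \ref{lem:jets} small, then take $\rho$ small, and then $\kappa$ small. In the original scale, $g_\lambda$ then lies in $\mathcal O$, and $\gamma$ satisfies the two smallness conditions of lemma \ref{lem:top}.

Keep $\kappa$, the connections $A_0$ and the right inverses fixed. The contraction argument of proposition \ref{prop:glue} still solves \eqref{eq:ext} for all metrics in a small $C^\ell$ neighbourhood $\mathcal O_1\subset\mathcal O$ of $g_\lambda$, and the solutions depend continuously on the metric. As $D$ is compact, the two smallness conditions hold throughout $\mathcal O_1$, after shrinking it. So for every regular $g\in\mathcal O_1$, lemma \ref{lem:top} gives classes $\mathbf x_1,\mathbf y_1$ of $M_k(g)$ with $\mathbf x_1\cdot\mathbf y_1=\pm1$. The class $\mathbf x_1$ has degree at most $i_0$. It vanishes in the homology of $\cM$, and hence in that of $\cB_k^*$. The connections which carry these classes have curvature bounded uniformly over $\mathcal O_1$.

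Now repeat the construction inside $\mathcal O_1$, with $\kappa$ so small that the curvature of each new connection somewhere exceeds this bound. After $n$ steps we reach a nonempty open set $\mathcal O_n\subset\mathcal O$ in which every regular metric has $n$ such pairs with disjoint carriers. Then $\mathbf x_j\cdot\mathbf y_l=\pm\delta_{jl}$, so the $\mathbf x_j$ are linearly independent.

Since $\mathcal O$ was arbitrary, there is an open dense set $\mathcal O_{k,n}$ of metrics whose regular members have a kernel of dimension at least $n$. Intersecting these sets over $k\geq k_0$ and $n\geq1$, and with the residual set of regular metrics, proves the theorem.
\end{proof}

\begin{proof}[Proof of theorem \ref{Main2}]
Let $g$ be a regular metric as in theorem \ref{Main}, and let $k\geq k_0$. Then $H_i(\cB^*_k,M_k(g);\Q)\neq0$ for some $i\leq i_0+1$. The framed spaces form a principal $SO(3)$-bundle over this pair. By the Serre spectral sequence, the framed pair has nonzero rational homology in the first such degree. Including the reducible connections, which have infinite codimension, does not change the weak homotopy type of the framed configuration space. So neither inclusion is a homology equivalence through a range tending to infinity. By the Hurewicz theorem, neither is a homotopy equivalence through such a range.
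\end{proof}

\end{document}
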